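\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\bc}{\mathbf C}
\newcommand{\br}{\mathbf R}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}

\begin{document}

\title[Hypoellipticity and Principal Type]
{The Hypoellipticity of Pseudodifferential\\ Operators and Systems of Principal Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
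\maketitle

\section{Introduction}

The purpose of this paper is to characterize hypoellipticity for classical
pseudodifferential operators of principal type on a $C^\infty$ manifold~$X$. We
treat scalar operators and square systems with constant characteristics, and we
assume neither analyticity nor finite type. A properly supported $N\times N$
system $P$ is called {\em hypoelliptic} in an open cone
$\Gamma\subseteq T^*X\setminus 0$ if
\begin{equation}\label{hypo}
\WF(u)\cap\Gamma=\WF(Pu)\cap\Gamma\qquad \forall\,u\in\mathcal D'(X,\bc^N).
\end{equation}
Thus the word is always used in the microlocal sense. When
$\Gamma=T^*X\setminus0$, it follows from \eqref{hypo} that $u$ is smooth wherever $Pu$ is.

Two neighboring properties are well understood for a scalar operator of
principal type with principal symbol $p$. Both involve condition $(\ol\Psi)$:
\begin{multline}\label{psibar}
\text{$\im(ep)$ never passes from positive to negative values}\\
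\text{along the flow of $H_{\re(ep)}$ in the set $\re(ep)=0$,}
\end{multline}
whatever the non-vanishing factor $e$. First, the adjoint $P^*$ is
microlocally solvable exactly when $(\ol\Psi)$ holds. This is the
Nirenberg--Treves conjecture. The necessity is due to Moyer and H\"ormander
\cite[Theorem~26.4.7]{ho:yellow} and the sufficiency to Dencker \cite{de:NT}.
Second, by the theorem of Egorov \cite{eg} and H\"ormander
\cite[Chapter~27]{ho:yellow}, $P$ is subelliptic exactly when $(\ol\Psi)$ holds
and $p$ is of finite type, which means that the iterated Poisson brackets of
$\re p$ and $\im p$ have no common zero. Dencker extended the solvability theorem to
systems with constant characteristics in \cite{de:sysolv}. In \cite{de:sub}
he proved solvability for quasi-symmetrizable systems, and subellipticity for
systems of finite type.

Hypoellipticity lies between these two properties: it follows from
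subellipticity and implies solvability of the adjoint. For differential
operators it was studied by Treves \cite{tr}. Under condition $(P)$, which
forbids all sign changes in \eqref{psibar}, H\"ormander
\cite{ho:prop} described the singularities of solutions in terms of one and two
dimensional bicharacteristics. When sign changes of infinite order are allowed,
no characterization has to our knowledge been available, even for scalar operators.

Our main result, Theorem~\ref{mainthm}, is that {\em $P$ is hypoelliptic if
and only if condition $(\ol\Psi)$ holds and the characteristic set contains no
curve or surface to which both $H_{\re p}$ and $H_{\im p}$ are tangent}. For
systems, $p$ is the eigenvalue of the principal symbol close to zero. In
particular, the lower order terms play no part. More precisely, under
$(\ol\Psi)$ such curves and surfaces fill a dense subset of
$\WF(u)\setminus\WF(Pu)$, see Theorem~\ref{densethm}.

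The difficulty is one of localization. Lerner \cite{le:ex} showed that
$(\ol\Psi)$ does not give an estimate with a loss of one derivative. The
estimate with a loss of $3/2$ derivatives \cite{le:cut} cannot absorb the
commutator with a cutoff. In fact, a hypoelliptic operator of principal type
need not be hypoelliptic with any finite loss of derivatives, see
Example~\ref{cheese}. We shall therefore prove a Carleman estimate under condition
$(\ol\Psi)$, Theorem~\ref{carlthm}, with weights of arbitrarily high order and a
loss independent of that order. For $p=\tau+if$, the exponent of the weight
contains a time integral of the regularized length of the gradient of $f$. Its Hessian is not
uniformly bounded, but it is uniformly bounded from below, and this turns out to be enough.

The multiplier in the proof is a shifted version of the one of Dencker
\cite{de:NT} and Lerner \cite{le:cut}, who built on Beals and Fefferman \cite{bf}. The
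signed distance, the use of Wick quantization and the weights in
Lemmas~\ref{geomlem} and~\ref{mulem} are theirs. We give complete proofs, since we
need a lower bound that survives the shift. Weights of variable order are
classical in the study of singularities, see \cite{ho:prop}, and Carleman estimates for
degenerate complex vector fields were used by Strauss and Treves \cite{st}.
Systems with characteristics of variable multiplicity are not treated here.

\section{Hypoellipticity of Systems}

Let $P\in\Psi^m_{cl}(X)$ be a properly supported $N\times N$ system with principal
symbol $\sigma(P)$. We write
$H_pa=\{p,a\}=\partial_\xi p\cdot\partial_xa-\partial_xp\cdot\partial_\xi a$.

\begin{defn}\label{ptdef}
We say that $P$ is of {\em principal type with constant characteristics} in
$\Gamma$ if the following holds near every $w_0\in\Gamma$ where $\sigma(P)$ is
singular. The matrix $\sigma(P)(w)$ has only one eigenvalue $p(w)$ close to
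zero, its algebraic and geometric multiplicities are equal, and $H_p(w_0)$ is not
a complex multiple of the radial vector field.
\end{defn}

The multiplicity is then locally constant, and $p$ is smooth and homogeneous.
This is the class of \cite{de:sysolv} and \cite[Section~2]{de:sub}, with radial
points excluded. For $N=1$ it is the usual class of operators of principal type.
Conditions on $p$ will be understood to hold in a neighborhood of each
characteristic point in $\Gamma$.

\begin{rem}\label{normrem}
When studying $\WF(u)\setminus\WF(Pu)$ near a characteristic point, we may
assume that this point has $t=\tau=0$ and $\xi\ne0$ in coordinates $(t,x;\tau,\xi)$, and that
\begin{equation}\label{normform}
P=\partial_t-f^w(t,x,D_x)\id-(f'\cdot r)^w(t,x,D_x)-r_1^w(t,x,D_x).
\end{equation}
Here $f$ is real and homogeneous of degree one, and $f'$ is its gradient in
$Y=(x,\xi)$. The components of $r$ are smooth matrices such that $f'\cdot r$ is
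homogeneous of degree zero, and $r_1$ is classical of order $-1$. Condition
$(\ol\Psi)$ gives, locally,
\begin{equation}\label{sign}
f(t,Y)>0\ \text{ and }\ t'>t\implies f(t',Y)\ge0.
\end{equation}
\end{rem}

In fact, the spectral projection splits $\sigma(P)$ into $p\id$ and an invertible block.
The latter is removed by row and column operations with elliptic systems.
Malgrange's preparation theorem and conjugation with elliptic Fourier integral
operators then give $\partial_t-f^w\id+R(t,x,D_x)$ with $R$ of order zero, see
\cite[Sections~21.3 and~26.4]{ho:yellow} and \cite{de:sysolv}. Following
\cite{de:sysolv}, we finally conjugate with $E^w$, where
$\partial_tE+\sigma(R)E=0$ and $E=\id$ at $t=0$. The remaining term of order zero
is $iE^{-1}\{f,E\}$, which has the stated form.

\begin{defn}
A {\em bicharacteristic} of $p$ is a submanifold of $p^{-1}(0)$, of dimension one
or two, whose tangent space is at every point spanned by $H_{\re p}$ and $H_{\im p}$.
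\end{defn}

This notion is invariant under canonical transformations and under multiplication of
$p$ by non-vanishing factors. A bicharacteristic may be arbitrarily small.

\begin{rem}\label{leafrem}
Let $p=p_1+ip_2$ satisfy $(\ol\Psi)$, and let $H_{p_1}$ and $H_{p_2}$ be linearly
independent at $w_0\in p^{-1}(0)$. Then we have near $w_0$
\begin{equation}\label{bracket}
\{p_1,p_2\}=c_0+c_1p_1+c_2p_2,\qquad c_j\in C^\infty,\quad c_0\ge0.
\end{equation}
If $w_0\in S\subseteq p^{-1}(0)$ and $S$ is locally invariant under both Hamilton flows,
then $S$ contains a two dimensional bicharacteristic through $w_0$.
\end{rem}

In fact, $\{p_1,p_2\}\ge0$ on $p^{-1}(0)$ by $(\ol\Psi)$, and we get \eqref{bracket} by using
$p_1$ and $p_2$ as coordinates. On $S$ we have $H_{p_1}p_2=0$. Hence $c_0=0$ and $dc_0=0$ there, so
$[H_{p_1},H_{p_2}]=c_1H_{p_1}+c_2H_{p_2}$ on $S$. Along its orbits in $S$, the flow of
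$H_{p_2}$ therefore preserves the plane spanned by the two fields. It follows that
$\exp(sH_{p_2})\exp(tH_{p_1})w_0$ parametrizes a bicharacteristic.

Under $(\ol\Psi)$, every submanifold of $p^{-1}(0)$ to which both fields are tangent
thus contains a bicharacteristic. Indeed, if the fields are everywhere dependent on it,
we can take an integral curve. Our main result is the following.

\begin{thm}\label{mainthm}
Let $P\in\Psi^m_{cl}(X)$ be an $N\times N$ system of principal type with constant
characteristics in the open cone $\Gamma$. Then $P$ is hypoelliptic in $\Gamma$
if and only if $p$ satisfies condition $(\ol\Psi)$ and has no bicharacteristics in $\Gamma$.
\end{thm}

It will be deduced from two more precise statements.

\begin{thm}\label{densethm}
Let $P$ be of principal type with constant characteristics in $\Gamma$, and let $p$
satisfy $(\ol\Psi)$. For every $u\in\mathcal D'(X,\bc^N)$, the union of the
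bicharacteristics contained in $S=\Gamma\cap\WF(u)\setminus\WF(Pu)$ is dense in $S$.
\end{thm}

\begin{prop}\label{existprop}
Let $P$ be of principal type with constant characteristics in $\Gamma$. Every
bicharacteristic in $\Gamma$ meets $\WF(u)\setminus\WF(Pu)$ for some $u$.
\end{prop}

\begin{exe}
Let $0\le a,V\in C^\infty(\br)$, and consider
$$
P=D_t+ia(t)\bigl(D_x+tV(x)|D_y|\bigr)
$$
in the cone $\eta\ne0$. Condition $(\ol\Psi)$ holds, since it suffices to check
\eqref{sign} by \cite[Theorem~26.4.12]{ho:yellow}. One dimensional
bicharacteristics exist exactly when $a$ vanishes on an interval. If $a\not\equiv0$, two dimensional
ones exist exactly when $V$ vanishes on an interval. So $P$ is hypoelliptic if and only if
$a^{-1}(0)$ and $V^{-1}(0)$ have empty interior. The same is true of $P\id_N+R$
for any system $R\in\Psi^0_{cl}$. The two zero sets may have positive measure, and no
rate of vanishing enters.
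\end{exe}

The next example shows that Theorem~\ref{mainthm} has no version with a fixed loss of
derivatives. It uses a Swiss cheese set, as Sibony \cite{si} did for the $\ol\partial$ problem.

\begin{exe}\label{cheese}
Let $P=\partial_{\bar z}-\varphi_{\bar z}(z)D_y$, where $z\in\bc$, $|z|<1/2$,
$y\in\br/2\pi\mathbf Z$, and $\varphi$ is smooth and subharmonic. Then
$\{\re p,\im p\}=\eta\Delta\varphi/4$. So $P$ is hypoelliptic in the cone $\eta>0$ as soon as
$\Delta\varphi>0$ on a dense set. We can choose such a $\varphi$ so that for every $k\ge2$
there is a $u$ with $\WF(u)\subseteq\{\eta\ge0\}$, $Pu\in L^\infty$ and
$u\notin H^{loc}_{(2-k)}$. Observe that $P$ is elliptic when $\eta=0$.
\end{exe}

In fact, take a dense sequence $z_j\ne0$ and $c_j>0$ with
$\sum c_j\log(2/|z_j|)\le1/2$, and put $2r_j=e^{-1/c_j}\le|z_j|/2$. Let $\varphi_j$ be smooth
and subharmonic, equal to $\log|z-z_j|$ for $|z-z_j|\ge r_j$, with
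$\Delta\varphi_j(z_j)>0$. Let $0\le\chi_n\le1$ be smooth, vanish on the first $n$ of these discs and equal $1$
outside their doubles. Below, $C_n$ depends only on these data. Choose increasing integers
$\eta_n\ge2^n$ with $C_n\le\log\eta_n$. Then choose $0<\epsilon_j\le1$ so that
$\varphi=\sum\epsilon_j\varphi_j\in C^\infty$ and $\eta_n\sum_{j>n}\epsilon_j|\varphi_j|\le1$. Put
$$
u_n=\eta_n^{2k}\chi_ne^{\eta_n(\varphi+iy)}\prod_{j\le n}(z-z_j)^{m_j},\qquad
m_j=\lceil2kc_j\log\eta_n-\epsilon_j\eta_n\rceil.
$$
Then $|u_n|\le3\eta_n^{2k}$ and $|Pu_n|\le C_n$, while $|u_n|\ge\eta_n^k/C_n$ for $|z|\le1/C_n$.
The distribution $u=\sum u_n/\eta_n$ has the stated properties. The last one follows by testing
against $u_n/|u_n|$ cut off to $|z|\le1/C_n$.

\begin{proof}[Proof of Proposition~\ref{existprop}]
We use the Hermite distributions of \cite{bg}. We may assume that $\sigma(P)=p\id$ has degree one.
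Near a suitable point, the bicharacteristic generates a conic manifold
$\Sigma\subseteq p^{-1}(0)$ of dimension $k+1$ to which $H_p$ is tangent. Here $k=1$ for a curve, and for
a surface everywhere tangent to the radial field. Otherwise $k=2$. In all cases
$H_p$ induces an elliptic complex vector field on $\Sigma/\br_+$. By Euler's identity the
canonical one form vanishes on $\Sigma$. After a homogeneous canonical transformation
\cite[Section~21.2]{ho:yellow} we may therefore assume that
$$
\Sigma=\{(t,y,z;\tau,\eta,\lambda):\ y=\eta=0,\ \tau=0,\ z=0,\ \lambda>0\}
$$
near $t=0$, where $t\in\br^k$ and $z\in\br$. Tangency of $H_p$ gives
$\partial_yp=\partial_\eta p=0$ on $\Sigma$. The induced field is $c(t)\cdot\partial_t$, where $c=\partial_\tau p|_\Sigma$.
If $k=2$, it is a non-vanishing multiple of the Cauchy--Riemann operator in isothermal coordinates.

Let
$$
u=\int e^{iz\lambda}v(t,\lambda^{1/2}y,\lambda)\,d\lambda,\qquad
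v(t,s,\lambda)\sim\sum_{j\ge0}\lambda^{-j/2}v_j(t,s),
$$
where $v$ vanishes for $\lambda<1$, is smooth in $t$ and is a Schwartz function of $s$.
Then $\WF(u)\subseteq\Sigma$. The operators $y$ and $D_yD_z^{-1}$ lower the order of the amplitude by
$1/2$, while $z$ and $D_tD_z^{-1}$ lower it by $1$. Taylor expansion of the full symbol at $\Sigma$ shows that
$Pu$ has the same form modulo $C^\infty$. Its coefficients are
\begin{equation}\label{transport}
\bigl(c(t)\cdot D_t+Q^w(t,s,D_s)+R_j(t)\bigr)v_j+\sum_{l<j}P_{jl}v_l.
\end{equation}
Here $Q$ is a scalar quadratic form independent of $j$, and $R_j$ is a matrix. The $P_{jl}$ are
differential operators in $(t,s)$ whose coefficients are polynomials in $s$.

On a small interval or disc $I\ni0$ we solve the Riccati equation
$$
\tfrac12\,c\cdot\partial_t\w{A(t)s,s}+Q(t,s,A(t)s)=0,\qquad A(0)=i\id,
$$
for a symmetric matrix $A$ with $\im A>0$. For $k=2$ this is the local existence
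theorem for semilinear Cauchy--Riemann systems \cite{nw}. The operator acting on $v_j$ in
\eqref{transport} then preserves the products of $e^{i\w{As,s}/2}$ with vector valued polynomials in
$s$ of degree at most any given number. On the coefficients of these polynomials it acts as
$c\cdot D_t+C(t)$, with $C$ a smooth matrix. Such a system is surjective on $C^\infty(I)$, and has
null solutions with any prescribed value at $0$. For $k=2$ this holds because the system defines a holomorphic
vector bundle \cite{km}, which is trivial on the disc \cite[\S30]{fo}. We can thus make all the coefficients
\eqref{transport} vanish on $I$, with $v_0(0,0)\ne0$. After a cutoff in $t$, the ray of $\Sigma$ over $t=0$ lies in
$\WF(u)\setminus\WF(Pu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
The sufficiency follows from Theorem~\ref{densethm}, which is proved in Section~\ref{singsect}.
If $P$ is hypoelliptic, then there are no bicharacteristics by Proposition~\ref{existprop}.
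To obtain $(\ol\Psi)$, let $K\subset\Gamma$ be a closed cone with compact base, and let $X_0$ be a compact
neighborhood of its projection. Take a properly supported $A\in\Psi^0_{cl}$ which is elliptic outside $\Gamma$ and has
$\WF(A)\cap K=\emptyset$. If $Pu$ and $Au$ are smooth then so is $u$. The closed graph theorem gives, for some~$k$,
$$
\mn u_{(1)}\le C(\mn{Pu}_{(k)}+\mn{Au}_{(k)}+\mn u),\qquad u\in C_0^\infty(X_0).
$$
By Rellich's theorem, the common kernel of $P$ and $A$ in $C_0^\infty(X_0)$ has a finite basis
$\psi_j$, and $\mn u$ may be replaced by $\sum|\w{u,\psi_j}|$. By the Hahn--Banach theorem,
every $g\in L^2_{loc}$ equals $P^*v_1+A^*v_2+\sum c_j\psi_j$ in the interior of $X_0$, for some distributions $v_1$ and $v_2$. Thus
$K\cap\WF(P^*v_1-g)=\emptyset$, which means that $P^*$ is solvable at $K$. Solvability at every such $K$ implies
$(\Psi)$ for $\ol p$, that is, $(\ol\Psi)$ for $p$. This is \cite[Theorem~26.4.7]{ho:yellow} for $N=1$. For systems, see
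\cite[Theorem~2.7]{de:sysolv} and \cite{dw}.
\end{proof}

\section{Weighted Estimates}

In this section $Y=(x,\xi)\in\br^{2d}$, and primes on functions denote derivatives in $Y$.
The space $C_b^\infty$ consists of the functions which are bounded together with all their derivatives.
To begin with, $a^w=a^w(x,hD_x)$ is the semiclassical Weyl quantization \cite{zw}, and
$$
\Lambda=k\log(1/h),
$$
where $k\ge1$ is arbitrary but fixed as $h\to0$.

\begin{lem}\label{conjlem}
Let $\phi$ be real and uniformly bounded, with $|\phi^{(j)}|\le C_j\Lambda^{j-1}$ for $j\ge1$.
Then $W=(e^{\Lambda\phi})^w$ is invertible on $L^2$ for small $h$, and for $a\in C_b^\infty$
$$
Wa^wW^{-1}=(a+ih\Lambda\{a,\phi\})^w+\mathcal O(h^2\Lambda^4).
$$
If $\phi\le c$ on $\supp a$ then $Wa^w=\mathcal O(e^{c\Lambda})$. If $\phi\ge c$ on $\supp a$ then
$a^wW^{-1}=\mathcal O(e^{-c\Lambda})$. If $\phi$ depends on $t$ and $\partial_t\phi$ satisfies the same bounds, then
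$(\partial_tW)W^{-1}=\Lambda(\partial_t\phi)^w+\mathcal O(h\Lambda^3)$.
\end{lem}

\begin{proof}
The symbols $e^{\pm\Lambda\phi}$ are bounded by a fixed power of $h$, and each derivative costs a
factor $\Lambda$. So the asymptotic expansions of their Weyl products are valid modulo
$\mathcal O(h^\infty)$. In $e^{\Lambda\phi}\#a\#e^{-\Lambda\phi}$ the exponentials cancel in every term. The term of
index $j$ is $\mathcal O(h^j\Lambda^{2j})$, and the first two are $a+ih\Lambda\{a,\phi\}$. Taking $a=1$, with both
signs of $\phi$, we find $W^{-1}=(e^{-\Lambda\phi})^w(1+\mathcal O(h^2\Lambda^4))$. All the statements now follow from
the expansions and the Calder\'on--Vaillancourt theorem.
\end{proof}

Let $f$, $r$ and $r_1$ be continuous functions of $t$ near $0$, with values in a bounded subset of
$C_b^\infty(\br^{2d})$. They may depend on $h$. We assume that $f$ is real and scalar and satisfies \eqref{sign} for all $Y$, and put
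\begin{equation}\label{Ldef}
L=\partial_t-h^{-1}f^w\id-(f'\cdot r)^w-hr_1^w.
\end{equation}
Given a real $\phi_0\in C_b^\infty(\br^{2d})$, we define for $|t|\le T$
\begin{equation}\label{phidef}
\phi(t,Y)=\phi_0(Y)+\frac1T\int_0^tt'\Bigl(\bigl(|f'(t',Y)|^2+\Lambda^{-2}\bigr)^{1/2}-\Lambda^{-1}\Bigr)\,dt'.
\end{equation}
Then $0\le\phi-\phi_0\le T\sup|f'|$, and Lemma~\ref{conjlem} applies to $W=(e^{\Lambda\phi})^w$.

\begin{thm}\label{carlthm}
There exist $T_0>0$ and $C$, depending only on the bounds for the symbols and for $\phi_0$, with the following
property. If $0<T\le T_0$ and $k\ge1$, then for all sufficiently small $h$
\begin{equation}\label{carl}
h^{1/2}\mn{Wv}\le C\mn{WLv},\qquad v\in C_0^1\bigl((-T,T),L^2(\br^d,\bc^N)\bigr).
\end{equation}
\end{thm}

The essential point is that neither $T_0$ nor the power of $h$ depends on $k$. For the proof we put
$$
\ve=h^{1/2},\qquad\kappa=\Lambda\ve,\qquad q(t,Y)=\ve^{-2}f(t,\ve Y),
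$$
and take $h$ so small that $\kappa^2\le\ve\le\kappa$. After a unitary dilation, $h^{-1}f^w(t,x,hD)$ becomes
$q^w(t,x,D)$. {\em For the rest of this section $a^w$ means $a^w(x,D)$.} We have
$|q^{(j)}|\le C_j\ve^{j-2}$. All constants below are independent of $h$, $k$, $t$ and $T\le1$.

A {\em weight} is a function $M>0$ with $M(Y)\le CM(Z)\w{Y-Z}^C$, where $\w{Y}=(1+|Y|^2)^{1/2}$. We write $a\in S(M)$ if
$|a^{(j)}|\le C_jM$ for all $j$. Let $G=\pi^{-d}e^{-|Y|^2}$. The Wick quantization $(a*G)^w$ satisfies
$\w{(a*G)^wu,u}=\int a|\mathcal Tu|^2dY$, where $\mathcal T$ is the isometric wave packet transform. We put
$\mn u_M^2=\int M|\mathcal Tu|^2dY$. We shall use the following standard facts, see
\cite[Chapter~2]{le:book} and \cite[Sections~18.4--18.6]{ho:yellow}.

\begin{enumerate}
\item[(C1)] If $a_j'\in S(M_j)$, then $a_1\#a_2-a_1a_2\in S(M_1M_2)$. If $a_j''\in S(M_j)$, then
$a_1\#a_2-a_1a_2-\frac1{2i}\{a_1,a_2\}\in S(M_1M_2)$.
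\item[(C2)] If $a\in S(M)$, then $|\w{a^wu,u}|\le C\mn u_M^2$. If $a\in S(M^{1/2})$, then $\mn{a^wu}\le C\mn u_M$.
\item[(C3)] If $a$ is real and $a''\in S(M)$, then $\w{a^wu,u}\ge\int(a-CM)|\mathcal Tu|^2dY$.
\end{enumerate}
Here (C2) is Schur's test for the kernel of $\mathcal Ta^w\mathcal T^*$, and (C3) follows from (C2) since $a*G-a\in S(M)$.

The open sets $U_t=\bigcup_{t'\le t}\{Y:q(t',Y)>0\}$ increase with $t$. By \eqref{sign},
$$
\{q(t,\cdot)>0\}\subseteq U_t\subseteq\{q(t,\cdot)\ge0\}.
$$
Define the truncated signed distance
$$
\delta(t,Y)=\min(\dist(Y,\complement U_t),1/\ve)-\min(\dist(Y,U_t),1/\ve).
$$
It is non-decreasing in $t$, has Lipschitz constant $1$ in $Y$, and satisfies $q\delta\ge0$. If $|\delta|<1/\ve$, then $q(t,\cdot)$ has a
zero at distance $|\delta|$ from $Y$. Given a function $\rho$, we write $a\in S(M,\rho)$ if $|a^{(j)}|\le C_jM\rho^{-j}$ for all $j$.

\begin{lem}\label{geomlem}
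For each $t$ there is a smooth weight $\rho\in S(\rho,\rho)$ with $c\w\delta\le\rho\le C/\ve$, such that
$\gamma=|q''|+\ve\rho\le C$ is a weight and $q\in S(\gamma\rho^2,\rho)$. Moreover, there is a $c_0>0$ with the following property. If
$\w\delta\le c_0\rho$ at $Y$, then in the ball with center $Y$ and radius $c_0\rho(Y)$
\begin{equation}\label{nondeg}
\delta\in S(\rho,\rho),\quad|\delta'|=1,\quad q=\alpha\delta,\quad
\alpha\in S(\gamma\rho,\rho),\quad\alpha\cong|q'|\cong\gamma\rho.
\end{equation}
\end{lem}

\begin{proof}
First let $\rho=\max(\w\delta,\rho_0)$, where $\rho_0\ge0$ solves $\rho_0|q''|+\ve\rho_0^2=|q'|$. Then $\rho\le C/\ve$ and
$|q'|\le\gamma\rho$, with equality when $\rho=\rho_0$. For $j\ge3$ we have $\ve^{j-2}\le C\gamma\rho^{2-j}$. The bound
$|q|\le C\gamma\rho^2$ follows by Taylor's formula from the nearby zero when $|\delta|<1/\ve$. Otherwise it follows from $|q|\le C\ve^{-2}$.

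Let $\rho$ and $\gamma$ be evaluated at $Y$, and let $|Z-Y|\le c\rho$. Then
$$
|q'(Z)-q'(Y)|\le Cc\gamma\rho,\qquad|q''(Z)-q''(Y)|\le Cc\,\ve\rho.
$$
For small $c$, inserting $2\rho$ and $\rho/2$ in the equation for $\rho_0(Z)$ shows that $\rho_0(Z)\le2\rho$, and that
$\rho_0(Z)\ge\rho/2$ if $\rho=\rho_0(Y)$. Since $\w\delta$ is Lipschitz, $\rho/2\le\rho(Z)\le2\rho$. Thus $|dY|^2/\rho^2$ is
slowly varying. By a partition of unity \cite[Section~1.4]{ho:yellow} we may replace $\rho$ by an equivalent function
in $S(\rho,\rho)$. It is Lipschitz and bounded below, hence a weight. So is $\gamma$, which is $\ge c\ve$ and has Lipschitz constant $C\ve$.

If $\w\delta\le c_0\rho$ with $c_0$ small, then $|\delta|<1/\ve$ and $|q'|\cong\gamma\rho$. The function $q(Y+\rho Z)/(\gamma\rho^2)$ is bounded in
$C^\infty$ for $|Z|\le1$. Its gradient at $0$ has length $\cong1$, and it has a zero with $|Z|\le c_0$. Where $q'\ne0$, the open set $U_t$
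agrees with $\{q>0\}$. So $\delta$ is locally the signed distance to a smooth hypersurface, and \eqref{nondeg} follows from the
implicit function theorem.
\end{proof}

Let $\mu_0=\theta\w\delta^2/\rho$, where the small constant $\theta\in(0,1)$ will be fixed in the proof of
Proposition~\ref{lowprop}. Constants may depend on $\theta$ unless we say otherwise. The weight $\mu_0$ is
uniformly Lipschitz in $Y$. For $|t|\le T$ put
\begin{gather*}
\delta_-(t)=\sup_{-T\le t'\le t}(\delta-\mu_0)(t'),\qquad\delta_+(t)=\inf_{t\le t''\le T}(\delta+\mu_0)(t''),\\
\mu=\delta_+-\delta_-,\qquad B=\frac{T-t}{2T}\,\delta_-+\frac{T+t}{2T}\,\delta_+.
\end{gather*}
The functions $\delta_\pm$ are non-decreasing in $t$ and uniformly Lipschitz in $Y$, and $\delta_-\le\delta\le\delta_+$. Hence
\begin{equation}\label{Bprop}
|B-\delta|\le\mu\le2\mu_0,\qquad\partial_tB\ge\mu/2T,
\end{equation}
where the last inequality holds in the sense of distributions.

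\begin{lem}\label{mulem}
The function $\mu$ is a weight, and $\ve\w\delta^2\le\gamma\w\delta^2/\rho\le C\mu$.
\end{lem}

\begin{proof}
We have $\mu=\inf\nu$ over $t'\le t\le t''$, where
$$
\nu=\Delta+\mu_0(t')+\mu_0(t''),\qquad\Delta=\delta(t'')-\delta(t')\ge0.
$$
Fix $Y$, $t'$ and $t''$. Functions without arguments are evaluated at $(t,Y)$. Either $\Delta\ge\w\delta/2$ or
$\w{\delta(t')}\ge\w\delta/2$. In both cases
\begin{equation}\label{nulow}
\nu\ge c\,\ve\w\delta^2.
\end{equation}
Suppose that $\nu\le c_1\w\delta$ with $c_1$ small. Then $\w{\delta(t')}\cong\w{\delta(t'')}\cong\w\delta$, and both $\rho(t')$ and $\rho(t'')$
are at least $R=\theta\w\delta^2/(4\nu)\gg\w\delta$. By \eqref{nondeg},
\begin{equation}\label{flat}
\text{$\delta(t',\cdot)$ and $\delta(t'',\cdot)$ have unit gradients and Hessians $\mathcal O(1/R)$}
\end{equation}
in the ball $|Z-Y|\le c_0R$, whose radius is at least $1$. Since $\Delta\ge0$ and $1/R\le C\nu$, we get $|\Delta'(Y)|\le C\nu$.
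Thus $\Delta(Z)\le C\nu\w{Z-Y}^2$ in this ball. The same bound follows from the Lipschitz continuity outside the ball, and
also when $\nu>c_1\w\delta$. As $\mu_0$ is a weight, so are $\nu$ and $\mu$.

If the last inequality of the lemma were false, there would be a sequence of data with $\gamma\w\delta^2/(\rho\nu)\to\infty$.
Since $\gamma\le C$, this gives $\rho/R\to0$ and $\nu/\w\delta\to0$. By \eqref{nulow} it also gives $\ve\rho/\gamma\to0$. Along a
subsequence, $q(t,Y+\rho Z)/(\gamma\rho^2)$ then converges locally uniformly to a polynomial $Q(Z)$ of degree exactly two.
By \eqref{flat} we may also assume that $\delta(t',Y+\rho Z)/\rho$ and $\delta(t'',Y+\rho Z)/\rho$ converge to non-constant affine
functions. These are ordered and agree at $0$, so they are the same function $\ell$. Hence $\delta(t,Y+\rho Z)/\rho\to\ell$,
and $Q\ell\ge0$ on $\br^{2d}$. This is impossible for a polynomial of degree three.
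\end{proof}

We now bring in the Carleman weight. Put
$$
s=\kappa t/T,\qquad g=J(q'),\qquad J(\xi)=(|\xi|^2+\kappa^{-2})^{1/2}-\kappa^{-1}.
$$
Then $\Phi(t,Y)=\Lambda\phi(t,\ve Y)$ satisfies $\partial_t\Phi=sg$. The function $J$ is convex, and
\begin{equation}\label{Jprop}
0\le|\xi|-J(\xi)\le\min(|\xi|,1/\kappa),\qquad|J^{(j)}(\xi)|\le C_j(|\xi|+1/\kappa)^{1-j},\quad j\ge1.
\end{equation}
By convexity, $g''\ge J'(q')q'''\ge-C\ve$. The integral in \eqref{phidef} is taken with a positive measure for both signs of
$t$. Therefore
\begin{equation}\label{Phiprop}
\Phi''\ge-C\kappa\ve,\qquad|\Phi^{(j)}|\le C_j\kappa^j,\quad j\ge1.
\end{equation}
We collect the terms of order zero in the matrix $e=sg+\ve q'\cdot r(t,\ve Y)$. By the chain rule,
\begin{equation}\label{eprop}
|e|\le C\kappa|q'|,\qquad e'\in S(\kappa\gamma),
\end{equation}
and $e\in S(\kappa\gamma\rho,\rho)$ wherever \eqref{nondeg} holds. Our multiplier is
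$$
b=B*G+s=\delta_1+\beta+s,\qquad\delta_1=\delta*G,\quad\beta=(B-\delta)*G\in S(\mu).
$$
We have $b\in S(\w\delta)$ and $b',\delta_1'\in S(1)$.

Let $\chi=\chi_0(\w\delta/(c_0\rho))$, where $\chi_0\in C_0^\infty(-1,1)$, $0\le\chi_0\le1$ and $\chi_0=1$ on $[0,1/2]$.
Then $\chi\in S(1,\rho)$. Taylor's formula, \eqref{nondeg} and the decay of $G$ give
\begin{equation}\label{zoneB}
\delta_1-\delta\in S(1/\rho)\qquad\text{on $\supp\chi$.}
\end{equation}
Lemma~\ref{mulem} gives
\begin{equation}\label{zoneA}
\rho\cong\w\delta\quad\text{and}\quad\gamma\rho\le C\mu\qquad\text{on $\supp(1-\chi)$.}
\end{equation}

\begin{prop}\label{lowprop}
If $\theta$ is small enough, then for every $|t|\le T$
$$
\re\w{(q+e)^wu,b^wu}\ge-C\mn u^2_{\mu+\kappa},\qquad u\in L^2(\br^d,\bc^N).
$$
\end{prop}

\begin{proof}
We have $q''\in S(\gamma)$, and $b''\in S(\mu+\w\delta/\rho)$ by \eqref{zoneB} and \eqref{zoneA}. So (C1) and
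Lemma~\ref{mulem} give $\re(b\#q)-bq\in S(\mu)$ and $b\#e-be\in S(\kappa)$. By (C2) it suffices to bound the real part of
$(b(q+e))^w$ from below. We split this symbol by means of $\chi^2$.

{\em Away from the regular sign changes.} Let $q_1=(1-\chi^2)q$. By \eqref{zoneA} we have $q_1'\in S(\mu)$. Hence $M=\mu+|q_1|$
is a weight, and $(bq_1)''\in S(M)$. Since $q$ does not change sign within distance $\kappa|\delta|$ of the point considered, Taylor's formula gives
$$
\kappa|\delta||q'|\le|q|+C\gamma\kappa^2\delta^2\le|q|+C\gamma\rho.
$$
Together with \eqref{eprop} and \eqref{zoneA}, this shows that $(1-\chi^2)be\in S(M)$. By (C2) and (C3),
$$
\re\w{((1-\chi^2)b(q+e))^wu,u}\ge\int(bq_1-C|q_1|-C\mu)|\mathcal Tu|^2dY.
$$
By \eqref{Bprop}, $\beta/\theta$ is bounded in $S(\w\delta)$ independently of $\theta$. So $|b-\delta|\le C+|\delta|/2$ for small
$\theta$, and
$$
bq_1-C|q_1|\ge|q_1|(|\delta|/2-C')\ge-C''\mu.
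$$
For the last step, observe that where $q_1\ne0$ and $|\delta|\le2C'$ we have $\rho\le C$, and thus $|q_1|\le C\gamma\rho\le C\mu$.

{\em Near the regular sign changes.} Write $\chi^2b(q+e)=(\zeta+\omega_1)(\zeta+\omega_0)$, where
$$
\zeta=\chi\alpha^{1/2}(\delta+s),\qquad\omega_0=\chi\alpha^{-1/2}(e-s\alpha),\qquad
\omega_1=\chi\alpha^{1/2}(\beta+\delta_1-\delta).
$$
By \eqref{nondeg} and \eqref{zoneB},
\begin{gather*}
\zeta',\ (\zeta+\omega_1)'\in S((\gamma\rho)^{1/2}),\qquad\zeta''\in S((\gamma/\rho)^{1/2}),\\
\omega_0'\in S(\kappa(\gamma/\rho)^{1/2}),\qquad\omega_1\in S((\gamma\rho)^{1/2}(\mu+1/\rho)).
\end{gather*}
Apply the second part of (C1) to $\re((\zeta+\omega_1)\#\zeta)$ and the first part to $(\zeta+\omega_1)\#\omega_0$. The errors lie in
$S(\gamma\mu+\gamma/\rho+\kappa\gamma)\subseteq S(\mu+\kappa)$. It remains to prove that
\begin{equation}\label{square}
\re\w{(\zeta+\omega_0)^wu,(\zeta+\omega_1)^wu}\ge-C\mn u_{\mu+\kappa}^2.
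\end{equation}

Since $q'=\alpha\delta'+\delta\alpha'$, we have $||q'|-\alpha|\le C\gamma|\delta|$. So \eqref{Jprop} gives
$$
|e-s\alpha|\le C\bigl(\min(\kappa\gamma\rho,1)+\kappa\gamma|\delta|+\ve\gamma\rho\bigr).
$$
This cancellation is the reason for the choice \eqref{phidef}. It gives
$|\omega_0|^2\le C(\kappa+\gamma\delta^2/\rho+\ve)\le C(\mu+\kappa)$. With the bound for $\omega_0'$ we get
$\omega_0\in S((\mu+\kappa)^{1/2})$, and so
\begin{equation}\label{om0}
\mn{\omega_0^wu}\le C\mn u_{\mu+\kappa}.
\end{equation}
Next, let $\lambda=\beta\delta_1/(1+\delta_1^2)\in S(\mu/\w\delta)$. The symbol $\lambda/\theta$ is bounded in $S(1)$ independently of
$\theta$, so we can fix $\theta$ with $\mn{\lambda^w}\le1/2$. On $\supp\chi$ we have $1+\delta_1^2-\delta_1(\delta+s)\in S(\w\delta)$. From this and (C1),
$$
\omega_1-\lambda\#\zeta\in S\bigl((\gamma\rho)^{1/2}(1/\rho+\mu/\w\delta)\bigr)\subseteq S(\mu^{1/2}),
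$$
where we used $\mu\le2\w\delta^2/\rho$. Thus $\mn{\omega_1^wu}\le\frac12\mn{\zeta^wu}+C\mn u_\mu$. Combining this with \eqref{om0} and the
Cauchy--Schwarz inequality, we obtain \eqref{square}.
\end{proof}

The antisymmetric part of the conjugated operator is handled by the one-sided bound in \eqref{Phiprop}.

\begin{prop}\label{commprop}
If $K=\{q,\Phi\}$, then $\re\w{iK^wu,b^wu}\ge-C\mn u^2_{\mu+\kappa}$.
\end{prop}

\begin{proof}
We have $K''\in S(\kappa^3/\ve)\subseteq S(\kappa)$. So (C1) gives
$$
2\re(b\#iK)\equiv H_bH_q\Phi\equiv\Phi''(H_b,H_q)\equiv F(H_b,H_q)\quad\text{modulo $S(\kappa)$,}
$$
where $F=\Phi''+C\kappa\ve\id\ge0$ and $|F^{(j)}|\le C_j\kappa^{2+j}$. By \eqref{zoneA} we have
$(1-\chi^2)F(H_b,H_q)\in S(\mu)$. On $\supp\chi$ we have $b'-\delta'\in S(\mu+1/\rho)$ and
$q'-\alpha\delta'\in S(\gamma\w\delta)$. Since $\kappa^2\le\ve\le C/\rho$, it follows that
$$
F(H_b,H_q)-A\in S(\mu),\qquad A=\chi^2\alpha F(H_\delta,H_\delta)\ge0.
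$$
Finally, $A'\in S(\kappa^2\gamma\rho(\kappa+1/\rho))\subseteq S(\kappa)$, so $A^w\ge-C\kappa$ by (C3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{carlthm}]
By Lemma~\ref{conjlem}, the dilation transforms $WLW^{-1}$ into
$$
L_\Phi=\partial_t-(q+e+iK)^w+R,\qquad\mn{R(t)}\le C_kh\Lambda^4\le\ve
$$
for small $h$. Let $u$ be the transform of $Wv$. By Lemma~\ref{mulem} and (C2),
\begin{equation}\label{bbound}
\ve(\mn u^2+\mn{b^wu}^2)\le C\mn u_\mu^2
\end{equation}
for each $t$. In particular, $|\w{Ru,b^wu}|\le C\mn u_\mu^2$. From \eqref{Bprop} and $\partial_ts=\kappa/T$ we get
$$
-\re\int\w{\partial_tu,b^wu}\,dt=-\frac12\iint(B+s)\,\partial_t|\mathcal Tu|^2\,dt\,dY
\ge\frac1{4T}\int\mn u^2_{\mu+\kappa}\,dt.
$$
Propositions~\ref{lowprop} and~\ref{commprop} now give
$$
-\re\int\w{L_\Phi u,b^wu}\,dt\ge\Bigl(\frac1{4T}-C\Bigr)\int\mn u^2_{\mu+\kappa}\,dt,
$$
with $C$ independent of $T$ and $k$. For small $T$, the Cauchy--Schwarz inequality and \eqref{bbound} yield
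$\ve\mn u\le C\mn{L_\Phi u}$ in $L^2(\br^{1+d})$. This is \eqref{carl}.
\end{proof}

\section{Singularities of Solutions}\label{singsect}

We return to the semiclassical quantization. Recall that a point $w\in T^*\br^n\setminus0$ is outside $\WF(u)$ if and only if
$\chi^wu=\mathcal O(h^\infty)$ for some $\chi\in C_0^\infty$ with $\chi(w)\ne0$, see \cite[Section~8.4]{zw}. We may assume that $u$ has compact
support. Then $\chi^wu$ and $P\chi^wu$ are $\mathcal O(h^{-M})$ in $L^2$, for a fixed $M$, whenever $\chi\in C_0^\infty$.

By Remark~\ref{normrem} we can work in a small cone which does not meet $\WF(Pu)$, and in which $P$ is of first order with
principal symbol $p\id$ satisfying $(\ol\Psi)$. The set $S\subseteq p^{-1}(0)$ is relatively closed there. We first consider the points where the
two Hamilton fields are independent. There a classical convexification argument is enough.

\begin{prop}\label{twoprop}
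If $H_{\re p}$ and $H_{\im p}$ are linearly independent at $w_0\in S$, then $S$ contains a two dimensional bicharacteristic through $w_0$.
\end{prop}

\begin{proof}
Write $p=p_1+ip_2$. By Remark~\ref{leafrem} it suffices to show that $S$ is invariant under both flows near $w_0$. By Bony's theorem
\cite{bo}, see also \cite[Section~8.5]{ho:yellow}, this is true if $H_p\psi(w_1)=0$ whenever $\psi$ is real and smooth and $\psi|_S$ has a local
maximum at a point $w_1$ near $w_0$.

Suppose that $H_p\psi(w_1)\ne0$. We may assume that the maximum is strict and that $\psi(w_1)=0$. Let $\phi\in C_0^\infty$ be equal to $\psi+A\psi^2$ near
$w_1$. Then $\phi|_S$ also has a strict local maximum at $w_1$. For large $A$ we have, with $c_j$ as in \eqref{bracket},
$$
(H_{p_1}^2+H_{p_2}^2+c_1H_{p_2}-c_2H_{p_1})\phi\ge2\qquad\text{near $w_1$.}
$$
Let $W=(e^{\Lambda\phi})^w$. By Lemma~\ref{conjlem}, $hWPW^{-1}=a_1^w+ia_2^w+\mathcal O(h)$ microlocally near $w_1$, where
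$$
a_1=p_1-h\Lambda H_{p_2}\phi,\qquad a_2=p_2+h\Lambda H_{p_1}\phi.
$$
For small $h$ we obtain from \eqref{bracket} that $\{a_1,a_2\}\ge c_1a_1+c_2a_2+h\Lambda$ in a fixed neighborhood of $w_1$.

Take $\chi\in C_0^\infty$ supported in this neighborhood and equal to $1$ near $w_1$, such that $\phi\le-3c<0$ on $S\cap\supp d\chi$. Put $v=W\chi^wu$.
The sharp G\aa rding inequality gives
\begin{align*}
\mn{(a_1^w+ia_2^w)v}^2&=\mn{a_1^wv}^2+\mn{a_2^wv}^2+\w{i[a_1^w,a_2^w]v,v}\\
&\ge h^2(\Lambda-C)\mn v^2-\mathcal O(h^\infty).
\end{align*}
Hence $\mn v\le\mn{WP\chi^wu}+\mathcal O(h^\infty)$ for small $h$. Microlocally outside $S\cap\supp d\chi$ we have $P\chi^wu=\mathcal O(h^\infty)$. So the right
side is $\mathcal O(h^{2ck-M})$ by Lemma~\ref{conjlem}. If $\chi_1$ is supported where $\chi=1$ and $\phi\ge-c$, the same lemma gives
$\chi_1^wu=\mathcal O(h^{ck-M})$. As $k$ is arbitrary, $w_1\notin S$, which is a contradiction.
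\end{proof}

At the remaining points we use Theorem~\ref{carlthm}.

\begin{prop}\label{oneprop}
Let $P$ have the form \eqref{normform}, and assume that $f'=0$ on $S$ near $w_0\in S$. Then $S$ contains a segment of the line through
$w_0$ in the $t$ direction, with $w_0$ as an end point.
\end{prop}

\begin{proof}
Let $w_0$ be given by $t=\tau=0$ and $Y=Y_0$. Multiply the symbols in \eqref{normform} by a non-negative cutoff in $Y$ which equals $1$ near $Y_0$.
Then \eqref{sign} holds for all $Y$ and small $t$, and near $w_0$ the operator $P$ agrees microlocally with an operator $L$ of the form \eqref{Ldef}.

Take $0\le\vartheta\in C_0^\infty(-1,1)$ equal to $1$ near $0$. For $0<\ell\le1$, let $L_\ell$ be obtained from $L$ by replacing $f$ with
$$
f_\ell=\vartheta\bigl(\ell^{-4}(f^2+|f'|^4)\bigr)f.
$$
This function satisfies \eqref{sign}. Near $w_0$ it equals $f$ in a neighborhood of $S$, because $f$ and $f'$ vanish on $S$. The substitution $Y=Y_0+\ell Z$ transforms $L_\ell$
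unitarily into an operator of the form \eqref{Ldef} with parameter $h/\ell^2$. Its symbols are
$$
\vartheta(F^2+|F'|^4)F,\qquad\ell r,\qquad\ell^2r_1,\qquad\text{where }F=\ell^{-2}f(t,Y_0+\ell Z).
$$
They are bounded in $C_b^\infty$ {\em uniformly in $\ell$}, since the derivatives of $F$ of order at least two are. Fix $\phi_0(Z)$ equal to $0$ for $|Z|\le1$ and
to $-2$ for $|Z|\ge2$. We can then choose a small $T$, independent of $\ell$, so that Theorem~\ref{carlthm} applies and $0\le\phi-\phi_0\le1$.

Suppose that the conclusion fails. Then there are $-T<t_1<0<t_2<T$ such that the points with $t=t_j$, $\tau=0$ and $Y=Y_0$ are outside $S$.
Choose $\psi\in C_0^\infty(-T,T)$ equal to $1$ near $0$, with $\psi'$ supported close to $t_1$ and $t_2$. Choose $\chi(Y)\in C_0^\infty$ equal to $1$ near $Y_0$, with support so
small that no point of $S$ has $(t,Y)\in\supp\psi'\times\supp\chi$. Now fix $\ell$ so that $\chi=1$ for $|Y-Y_0|\le4\ell$. Let $\chi_1\in C_0^\infty(\br)$ have
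small support and equal $1$ near $0$, and put
$$
v=\psi(t)\chi_1(hD_t)\chi^w(x,hD_x)u.
$$
Then $L_\ell v=\mathcal O(h^{-M-1})$. Microlocally outside $S\cap\{Y\in\supp d\chi\}$ we have $L_\ell v=\mathcal O(h^\infty)$, and in particular this holds where $|Z|\le3$.
Since $\phi\le-1$ for $|Z|\ge2$, Lemma~\ref{conjlem} gives $WL_\ell v=\mathcal O(h^{k-M-1})$. Let $\chi_2$ be supported in $|Z|\le1$, where $\phi\ge0$, and
equal to $1$ at $Z=0$. By Lemma~\ref{conjlem} and Theorem~\ref{carlthm},
$$
\mn{\chi_2^wv}\le C\mn{Wv}=\mathcal O(h^{k-M-3/2}).
$$
None of the cutoffs depends on $k$. Thus $w_0\notin\WF(u)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{densethm}]
Let $w_0\in S$, and take an arbitrarily small neighborhood of $w_0$ in which $P$ has the form \eqref{normform}. If $H_\tau$ and $H_f$ are linearly independent at
some point of $S$ in this neighborhood, then Proposition~\ref{twoprop} gives a bicharacteristic in $S$ through that point. Otherwise $df=0$ on $S$ in this neighborhood, because
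$f$ does not depend on $\tau$. Proposition~\ref{oneprop} then gives a segment in $S$ ending at $w_0$. On this segment $H_f=0$ and $H_\tau=\partial_t$ is tangent, so its interior is a one
dimensional bicharacteristic. This proves Theorem~\ref{densethm}, and completes the proof of Theorem~\ref{mainthm}.
\end{proof}

\end{document}
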